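\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[letterpaper,margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathscr F}
\newcommand{\eps}{\varepsilon}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\step}[1]{\medskip\noindent{\bf $\bullet$ #1.}}

\begin{document}
\title[Truncation level one for almost every hypersurface]{The Sharp Second Main Theorem with Truncation Level One for Almost Every Projective Hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32H30, 32Q45, 14J70}

\begin{abstract}
We prove that for almost every hypersurface $D\subset\PP^n$ of degree $d$, every nonconstant holomorphic curve $f:\C\to\PP^n$ not contained in $D$ satisfies, for every $\eps>0$,
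\[
(d-2n)T_f(r)\le_{\mathrm{exc}}N_f^{[1]}(r,D)+\eps T_f(r).
\]
There is no restriction on $n$ or $d$, and the constant $2n$ is optimal. The degrees of the components of $D$ may be prescribed. In particular, the complement of almost every hypersurface of degree at least $2n+1$ is Kobayashi hyperbolic, in every dimension.
\end{abstract}
\maketitle

\section{Introduction}

We use the notation of \cite{NW}. Thus $N_f^{[1]}(r,D)$ counts $f^{-1}(D)$ without multiplicities, and $\le_{\mathrm{exc}}$ denotes an inequality valid outside a set of radii of finite Lebesgue measure. Our starting point is the following result, due to Noguchi--Winkelmann--Yamanoi \cite{NWY} for $p=1$ and to Wang \cite{Wang} in general.

\begin{theoremA}\label{A}
Let $D$ be a reduced divisor on a semi-abelian variety $A$. There is an equivariant compactification of $A$ such that, for every holomorphic $f:\C^p\to A$ with Zariski-dense image and every $\eps>0$,
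\[
T_f(r,\overline D)\le_{\mathrm{exc}}N_f^{[1]}(r,D)+\eps T_f(r,\overline D).
\]
\end{theoremA}

The basic problem is to prove such inequalities without a group structure. For a simple normal crossing divisor $D\subset\PP^n$ of degree $d$, the conjecture of Griffiths and Vojta predicts the coefficient $d-n-1$ for algebraically nondegenerate curves. For arbitrary nonconstant curves the best one can hope for is $d-2n$.

For \emph{algebraic} curves and very general $D$, the coefficient $d-2n$ was obtained by Chen \cite{Chen} and Pacienza--Rousseau \cite{PR}. For entire curves, Eremenko--Sodin \cite{ES} proved a theorem with the constant $2n$, but it has no truncation and needs more than $2n$ components. For general irreducible $D$ of very large degree, theorems with truncation level one and a small coefficient are due to Huynh--Vu--Xie \cite{HVX} and Brotbek--Deng \cite{BD}. Recently Guo--Hou--Xie \cite{GHX} proved, for large $n$, that the complement of almost every hypersurface of degree $d\ge2n+1$ is hyperbolic. This concerns the case $N_f^{[1]}=0$. We prove the full inequality in all dimensions and degrees.

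\begin{theorem}[Main Theorem]\label{main}
Let $n\ge2$, let $d_1,\dots,d_q\ge1$ and put $d=\sum d_j$. For Lebesgue almost every tuple of hypersurfaces $D_j\subset\PP^n$ of degrees $d_j$, the divisor $D=\sum D_j$ has the following properties.
\begin{enumerate}
\item[(i)] For every nonconstant holomorphic $f:\C\to\PP^n$ with $f(\C)\not\subset D$ and every $\eps>0$,
\begin{equation}\label{smt}
(d-2n)T_f(r)\le_{\mathrm{exc}}N_f^{[1]}(r,D)+\eps T_f(r).
\end{equation}
\item[(ii)] If $q=1$ and $d\ge2n$, every holomorphic map $\C\to D$ is constant.
\end{enumerate}
\end{theorem}

The constant in \eqref{smt} is optimal. If $D$ consists of $d\ge2n$ general hyperplanes, the line joining $D_1\cap\dots\cap D_n$ to $D_{n+1}\cap\dots\cap D_{2n}$ meets $D$ in $d-2n+2$ points. The exponential map onto this line minus the two given points has $N_f^{[1]}\sim(d-2n)T_f$. Also, a general irreducible hypersurface of degree $2n$ meets some line in at most two points \cite{Za}.

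\begin{corollary}\label{cor}
For almost every hypersurface $D\subset\PP^n$ of degree $d$, every curve as in {\rm(i)} satisfies the truncated defect relation
\[
1-\limsup_{r\to\infty}\frac{N_f^{[1]}(r,D)}{d\,T_f(r)}\le\frac{2n}{d}.
\]
If $d\ge2n+1$, then $\PP^n\setminus D$ is complete hyperbolic and hyperbolically embedded in $\PP^n$.
\end{corollary}

The last assertion follows from (i), (ii) and Green's criterion \cite{Gr}. It settles the cases $d=2n+1$, $3\le n\le6$, listed as open in \cite[\S1.7]{GHX}. We do not obtain the coefficient $d-n-1$ for nondegenerate curves, and we do not show that the exceptional divisors form an algebraic set. For large $n$, part (ii) is weaker than the bound $2n-2$ of \cite{GHX}.

The algebraic theorem rests on the method of Clemens, Ein and Voisin \cite{Cl,Ein,Vo}. A curve attached to a very general $D$ deforms with $D$, and the deformations bound the degree of its conormal bundle. Entire curves do not come in countably many families, so they have no evident reason to deform. The idea of replacing countability by a measure estimate on the space of equations comes from \cite{GHX}. There the discs form a family of exponential complexity, and some directions of deformation must be discarded. To obtain \eqref{smt} we keep every direction. This takes two steps.

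(1) We show that the positive part of the logarithmic conormal bundle of $f$ is conormal to an algebraic foliation on a space of jets (Theorem \ref{key}). The proof combines Demailly's count of jet differentials \cite{De} (see also \cite{Ca}), the algebraicity method of Bost \cite{Bo}, Bogomolov--McQuillan \cite{BM} and Campana--P\u aun \cite{CP}, and McQuillan's use of the logarithmic derivative \cite{McQ}. The jet variety of $f$ may be very singular. We therefore do the counting on a smooth ambient variety, and only take a leading term along the jets of $f$.

(2) A leaf of a foliation depends on finitely many parameters. So do the hypersurfaces of degree $m$ that osculate it. A Sard-type argument in the spirit of Yomdin \cite{YC} shows that, for almost every $D$, all these hypersurfaces deform with $D$ at a speed polynomial in $m$. For $m=e^{\eta T_f(r)}$ they approximate $f$ with doubly exponential precision, while the speed costs only $O(\eta T_f(r))$.

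\section{Degrees of Differentials}

Until the end of Section \ref{var}, $f:\C\to\PP^n$ is transcendental. The radius $r$ runs through a fixed sequence tending to infinity, along which $T=T_f(r)$ satisfies
\begin{equation}\label{borel}
T_f(r+2/T)\le2T.
\end{equation}
By Borel's lemma, \eqref{borel} holds outside a set of finite measure. We fix a nonprincipal ultrafilter on the sequence and write $[\phi]=\lim\phi(r)/T$.

Let $\F$ be the field generated over $\C$ by $z$, the ratios of the coordinates of $f$, and all their derivatives. The lemma on the logarithmic derivative, in its form with two radii, gives by induction on the order
\begin{equation}\label{ldl}
T(r+\theta/T,g)=O(T),\qquad m(r,g'/g)=o(T)\qquad(g\in\F^*,\ 0\le\theta<2).
\end{equation}

A \emph{model} is a smooth projective variety $Y$ with $\C(z)\subset\C(Y)\subset\F$, on which $z$ is a morphism to $\PP^1$. It carries a tautological Zariski-dense curve $f_Y:\C\to Y$. A model $Y'$ is \emph{higher} than $Y$ if an inclusion $\C(Y)\subset\C(Y')$ in $\F$ induces a morphism $Y'\to Y$. Any finitely many elements of $\F$ are morphisms to $\PP^1$ on some higher model.

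A \emph{bundle} is a vector bundle $E$ on a model, identified with its pull-backs to higher models. We use the same letter for its generic fibre tensored with $\F$. Each $\F$-subspace becomes a subbundle on a higher model, so subspaces and quotients of bundles are bundles. Put $\deg E=[T_{f_Y}(r,\det E)]$. This is additive in exact sequences. Let $\mu_{\max}(E)$ be the supremum of $\deg/\rk$ over nonzero subspaces, and $\mu_{\min}(E)$ the infimum over nonzero quotients. Both are finite for $E\neq0$, and $\mu_{\min}$ of an extension is at least the smaller of the values for its two pieces.

On each model, $\deg$ is a numerical class which is nonnegative on effective divisors. Hence it is a movable class \cite{BDPP}. The tensor product theorem for movable classes \cite[Theorem 4.2]{GKP}, applied on a model where a given subspace is defined, yields
\begin{equation}\label{tensor}
\mu_{\max}(E\otimes E')\le\mu_{\max}(E)+\mu_{\max}(E'),\qquad
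\mu_{\min}(E\otimes E')\ge\mu_{\min}(E)+\mu_{\min}(E').
\end{equation}

An $\F$-linear map $\phi:E\to E'$ is a meromorphic section of $\operatorname{Hom}(E,E')$ along the curve. Its \emph{height} is $h(\phi)=[N(r,\phi)+m(r,\phi)]$, where $N$ counts poles and $m$ is the mean of $\log^+\|\phi\|$ for smooth metrics. We call $\phi$ \emph{bounded} if $h(\phi)=0$. Heights are subadditive under composition, and do not increase for induced maps of subquotients. Jensen's formula for the determinant gives
\begin{equation}\label{slope}
\begin{aligned}
\deg E'&\ge\deg E-h(\phi)\rk E&&\text{if $\phi$ is bijective},\\
\mu_{\min}(E')&\ge\mu_{\min}(E)-h(\phi)&&\text{if $\phi$ is surjective}.
\end{aligned}
\end{equation}
In particular, a bounded map vanishes if $\mu_{\min}(E)>\mu_{\max}(E')$.

Let $\Omega=\Omega_{\F/\C}$. Contraction with $d/dz$ and the Lie derivative are given by
\[
\iota(a\,dg)=ag',\qquad\nabla(a\,dg)=a'dg+a\,dg'.
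\]
Thus $\Omega$ is a finitely generated module over the Noetherian ring $\F[\nabla]$, of rank at most $n$. For a subspace $W$ put $W^{(k)}=W+\nabla W+\dots+\nabla^kW$.

We regard $\Omega_Y$ as a subspace of $\Omega$. For $W'\subset W\subset\Omega_Y$, we write $(W/W')_Y$ for the corresponding subquotient of the bundle $\Omega_Y$. If $Y'$ is higher than $Y$, the map $\Omega_Y\to\Omega_{Y'}$ is bounded. Hence \emph{the degree and $\mu_{\min}$ of $(W/W')_Y$ can only increase on passing to a higher model.} For a simple normal crossing divisor $B\subset Y$, put
\[
\mathcal N_{Y,B}=\ker\bigl(\iota:\Omega_Y(\log B)\to\F\bigr).
\]

\begin{lemma}\label{der}
\begin{enumerate}
\item[(i)] The section $dz$ of $\Omega_Y$ is bounded. The map $\iota$ on $\Omega_Y(\log B)$ has height at most $[N^{[1]}_{f_Y}(r,B)]$.
\item[(ii)] If $W\subset\Omega_Y$, then $\mu_{\min}(W^{(1)}_{Y'})\ge\mu_{\min}(W_Y)$ for some higher model $Y'$.
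\item[(iii)] Let $V\subset\mathcal N_{Y,B}$, $k\ge1$ and $\eps>0$. For a suitable model $Y'$, the $\F$-linear map
\[
\nabla^k:V\longrightarrow\bigl(\Omega_{Y'}/(\Omega_Y+V^{(k-1)})\bigr)_{Y'}
\]
has height at most $\eps$. If $V=\mathcal N_{Y,B}$ and $k=1$, we may take $\C(Y')$ to be the field $K_1$ generated by $\C(Y)$ and its first derivatives.
\end{enumerate}
\end{lemma}

\begin{proof}
We cover the models by finitely many compact sets contained in affine charts, and estimate on local frames. If $u\in\F$ is a morphism on $Y'$, then $\|du\|\le C(1+|u|^2)$ in $\Omega_{Y'}$. Part (i) follows from \eqref{ldl} and $\log r=o(T)$.

For (ii), write local frames of $W_Y$ as $\sum a_jdg_j$, with $a_j,g_j$ regular on a chart of a higher model. Make all $g_j'$ morphisms on $Y'$. Then $\sum(a_j'dg_j+a_jdg_j')$ is holomorphic while the curve is in the chart. On the compact set its norm is bounded by a polynomial in $|a_j'/a_j|$ and $|g_j'/g_j|$. So the linear surjection $\nabla:W_Y\to(W^{(1)}/W)_{Y'}$ is bounded, and \eqref{slope} applies.

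For (iii), take local coordinates $g_j$ on $Y$ with $B=\{g_1\cdots g_b=0\}$. A member of a local frame of $V$ has the form
\[
\omega=\sum_{j\le b}a_j\,d\log g_j+\sum_{j>b}a_j\,dg_j,
\]
with $a_j$ regular on a chart of a higher model. Modulo $\Omega_Y$, the form $\nabla^k\omega$ is an integral combination of the forms $a_j^{(k-i)}d\bigl((\log g_j)^{(i)}\bigr)$ and $a_j^{(k-i)}dg_j^{(i)}$, where $1\le i\le k$. Make the functions under $d$ morphisms on $Y'$. As before, the proximity term is $o(T)$. Poles occur only on $f_Y^{-1}(B)$, and have order at most $2k$.

Fix an integer $e_0$. The points where some component of $B$ is met with multiplicity greater than $e_0$ contribute at most $2k\deg\mathcal O(B)/e_0$ to the height. Consider any other point of $f_Y^{-1}(B)$, where $g_j$ has order $e_j\le e_0$ for $j\le b$. Choose $j_0$ with $e_{j_0}>0$. Then $s=g_{j_0}/g_{j_0}'$ has a simple zero, the functions $u_j=g_j/s^{e_j}$ are units, and
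\[
\omega=\sum_{j\le b}\frac{a_j}{u_j}\,du_j+\frac{\sum_{j\le b}e_ja_j}{s}\,ds+\sum_{j>b}a_j\,dg_j.
\]
The coefficient of $ds$ is holomorphic because $\iota\omega=0$. So $\omega=\sum c_l\,dh_l$, where $c_l,h_l$ are holomorphic at the point and belong to a finite list depending only on $e_0$ and the frames. If all $h_l^{(i)}$, $i\le k$, are morphisms on $Y'$, then $\nabla^k\omega$ has no pole. Now take $e_0$ large.

If $V=\mathcal N_{Y,B}$, the frames, and hence $c_l,h_l$, can be taken over $K_1$. For $k=1$ we have $\nabla\omega=\iota\,d\omega=\sum(c_l'dh_l-h_l'dc_l)$. So it suffices to make $c_l$ and $h_l$ morphisms.
\end{proof}

\section{Jet Estimates}

\begin{proposition}\label{jet}
Let $K_0\subset\F$ be a finitely generated subfield containing $\C(z)$. Let $K_k$ be generated by $K_0$ and its derivatives of order at most $k$, and put $M^k=\F\,dK_k$. For all large $k$, and every model $Y$ with $K_k\subset\C(Y)$,
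\[
\deg(M^k/M^{k-1})_Y\le0.
\]
\end{proposition}

\begin{proof}
The maps $\nabla:M^k/M^{k-1}\to M^{k+1}/M^k$ are surjective. Hence they are bijective for large $k$. Let $s$ be the common dimension. The proof has three steps.

\step{Reduction}
We claim that it suffices to treat the case $\C(Y)=K_k$, for all large $k$. Given any $Y$, we may pass to a higher model. By toroidalization \cite{ADK}, we may then assume that there is a toroidal morphism $(Y,B)\to(Y_0,B_0)$ of simple normal crossing pairs, where $Y_0$ is a model of $K_k$. The pull-back of $\Omega_{Y_0}(\log B_0)$ is a subbundle of $\Omega_Y(\log B)$. So the identity $M^k_Y\to\Omega_{Y_0}(\log B_0)$ is bounded.

By Lemma \ref{der}(i), $\omega\mapsto\omega-(\iota\omega)dz$ is a bounded map $M^k_Y\to\mathcal N_{Y_0,B_0}$. Compose it with the map $\nabla$ of Lemma \ref{der}(iii). We obtain a bijection
\[
(M^k/M^{k-1})_Y\longrightarrow(M^{k+1}/M^k)_{Y'}
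\]
of height at most $\eps$, with $\C(Y')=K_{k+1}$. The claim follows from \eqref{slope}.

So let $\C(Y)=K_k$, and put $N=\dim Y$ and $c=N-s-1$. Since $\iota$ maps $K_k\,dK_{k-1}$ to $K_k$, there is a basis $\theta_1,\dots,\theta_N$ of rational $1$-forms on $Y$ such that
\[
\iota\theta_i=0\quad(i\le c),\qquad\theta_{c+1}=dz,\qquad M^{k-1}=\langle\theta_1,\dots,\theta_{c+1}\rangle.
\]
The $s$ functions $u_i=\iota\theta_i$, $i>c+1$, generate $K_{k+1}$ over $K_k$. Since $K_{k+j}$ has transcendence degree $js$ over $K_k$, all the $u_i^{(j)}$, $j\ge0$, are algebraically independent over $K_k$.

Choose a smooth modification $\pi:Y'\to Y$ on which the spaces $\langle\theta_1,\dots,\theta_i\rangle$ are subbundles of $\pi^*\Omega_Y$. Let $L_i$ be the successive quotients. As $\deg L_{c+1}\ge0$, it is enough to prove
\begin{equation}\label{goal}
\sum_{i>c}\deg L_i\le0.
\end{equation}

\step{The auxiliary jet differential}
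Let $E$ be the pull-back to $Y'$ of the Green--Griffiths bundle of jet differentials on $Y$ of order $\kappa$ and weight $w$. Let $X_{ij}$, $1\le j\le\kappa$, be the $(j-1)$-st total derivative of $\theta_i$. The monomials $X^a$ with $\sum ja_{ij}=w$ form a basis of $E$ at the generic point. Put
\[
a_i=\sum_ja_{ij},\qquad|a|=\sum_ia_i,\qquad H_\kappa=\sum_{j\le\kappa}\frac1j,\qquad\ell=\Bigl\lfloor\frac{wH_\kappa}{N\kappa}\Bigr\rfloor.
\]
Filter $E$ by the order of vanishing at the constant jets, and refine by means of the flag. The graded pieces are the line bundles $L^a=\bigotimes L_i^{a_i}$, one for each monomial.

Fix $0<\eps<1$. Call $a$ \emph{typical} if $|a_i-\ell|\le\eps\ell$ for all $i$, and \emph{deficient} if $a_i<(1-\eps)\ell$ for some $i$. We first let $w\to\infty$ and then $\kappa\to\infty$. For a random monomial, $(ja_{ij}/w)$ becomes uniformly distributed on the simplex. So the limit law of $a_i/\ell$ as $w\to\infty$ is that of
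\[
\frac{N\kappa}{\sum_{i',j}e_{i'j}}\cdot\frac1{H_\kappa}\sum_j\frac{e_{ij}}j,
\]
with independent standard exponential variables $e_{ij}$. As $\kappa\to\infty$, this tends to $1$ in probability. Each of its moments stays bounded, by Minkowski's inequality. Moreover $\sum_je_{ij}/j$ has the law of the maximum of $\kappa$ independent exponential variables. It is therefore below $(1-\eps/2)\log\kappa$ with probability at most $\exp(-\kappa^{\eps/2})$. The deviations of $\sum e_{i'j}$ are exponentially rare. Thus the proportion of atypical monomials is $o(1)$, and that of deficient ones is $O(\kappa^{-N-1})$.

Fix a very ample $A$ on $Y'$, and an integer $C_1$ such that $(C_1-1)A+\sum t_iL_i$ is ample whenever all $|t_i|\le1$. Put
\[
\mathcal L=(L_1\otimes\dots\otimes L_N)^{-\ell}\otimes A^{\lceil C_1\eps\ell\rceil}.
\]
For typical $a$, Kodaira vanishing and Riemann--Roch give $h^1(L^a\otimes\mathcal L)=0$ and $h^0(L^a\otimes\mathcal L)\ge c_\eps\ell^N$, with $c_\eps>0$ independent of $\kappa$. For every $a$ we have $h^i(L^a\otimes\mathcal L)\le C(\ell+|a|)^N$. By Cauchy--Schwarz and the moment bound, the atypical $a$ contribute $o(\ell^N\rk E)$ in total.

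Let $E^>\subset E$ be the subbundle spanned by the monomials with $|a|>N(1+\eps)\ell$. All of them are atypical. Since $h^0-h^1$ is at least additive in a lower bound for $h^0$, that is, $h^0(E\otimes\mathcal L)\ge\sum_a(h^0-h^1)(L^a\otimes\mathcal L)$, we get
\begin{equation}\label{count}
h^0(E\otimes\mathcal L)-h^0(E^>\otimes\mathcal L)\ge(c_\eps-o(1))\ell^N\rk E.
\end{equation}

Now express the derivatives of local coordinates in terms of the $X_{ij}$. Each differentiation raises the pole order of the coefficients, along a fixed divisor, by a bounded amount. Hence, for global sections of $E\otimes\mathcal L$, the coefficient of a given $X^a$ lies in a space of dimension at most $Cw^N\le C'\kappa^N\ell^N$. The vanishing of all deficient coefficients therefore imposes only $o(\ell^N\rk E)$ linear conditions. By \eqref{count}, for large $\kappa$ and $w$ there is $P\in H^0(Y',E\otimes\mathcal L)$ such that
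\begin{equation}\label{P}
\text{$P$ has no deficient monomial, and has a monomial with $|a|\le N(1+\eps)\ell$.}
\end{equation}

\step{The leading term}
Let $P_0$ be the part of $P$ of lowest degree, say $\nu$, in the variables $X_{ij}$ with $i\le c$. By \eqref{P}, $\nu\le c\ell+2N\eps\ell$. Using \eqref{P} again, every monomial of $P_0$ satisfies
\begin{equation}\label{typ}
|a_i-\ell|\le3N\eps\ell\qquad(i\le c).
\end{equation}

Let $\gamma(z)$ be the $\kappa$-jet at $t=0$ of $t\mapsto f_Y(z+\phi(t))$, where $\phi$ is a polynomial with $\phi(0)=0$ and $\phi'(0)\ne0$. Then $X_{ij}(\gamma)=0$ for $i\le c$, and $X_{c+1,j}(\gamma)=\phi^{(j)}(0)$. For $i>c+1$, the $X_{ij}(\gamma)$ are obtained from the $u_i^{(j-1)}$ by an invertible triangular substitution. So for general $\phi$, the polynomial $P_0$ remains nonzero when we substitute $X_{ij}(\gamma)$ for all $i>c$.

The result of this substitution is the lowest term of the Taylor expansion of $P$ at $\gamma$ along the fibre of the jet bundle. It is a form of degree $\nu$ in the fibre differentials $dX_{ij}$, $i\le c$. Order the variables by $j$ and then by $i$, and take the lexicographically leading monomial of this form, with exponents $a_{ij}$.

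Local coordinates on $Y$, together with a local frame of $\pi^*\Omega_Y$ adapted to the flag, give another basis of fibre differentials. The change of basis is triangular for our order. In the new basis the leading monomial has the same exponents. Its coefficient is a polynomial in the derivatives of the local coordinates of $f_Y$, with coefficients regular on $Y'$. These local coefficients define a nonzero section of $\mathcal L\otimes\bigotimes_{i\le c}L_i^{a_i}$ along the curve, and it is bounded by \eqref{ldl}. Hence
\[
\deg\mathcal L+\sum_{i\le c}a_i\deg L_i\ge0.
\]
By \eqref{typ}, $\sum_{i>c}\deg L_i\le C\eps$, with $C$ independent of $\eps$. This proves \eqref{goal}.
\end{proof}

\section{The Foliation Theorem}

Proposition \ref{jet} bounds a total degree, in which positive and negative parts could cancel. We first remove the negative part. Fix $\eps>0$. Call a finite-dimensional $U\subset\Omega$ \emph{admissible} if $\mu_{\min}(U_Y)\ge-\eps$ for some model $Y$. Sums of admissible spaces are admissible. So are $U^{(1)}$ and $\F\,dz$, by Lemma \ref{der}. Hence the union $M$ of all admissible spaces is an $\F[\nabla]$-submodule containing $dz$. Write $Q_Y$ for the quotient bundle $\Omega_Y/(M\cap\Omega_Y)$.

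\begin{lemma}\label{M}
For every model $Y$ we have $\mu_{\max}(Q_Y)\le-\eps$. Moreover $M=\F\,dK$, where $K=\{a\in\F:da\in M\}$.
\end{lemma}

\begin{proof}
Suppose that $Q_Y$ has a nonzero subspace $W/(M\cap\Omega_Y)$ of slope at least $-\eps$. If we take one of least dimension, then it has $\mu_{\min}\ge-\eps$. Let $U\supset M\cap\Omega_Y$ be admissible. Our subspace maps boundedly onto $(W+U)/U$. So $W+U$ is admissible, a contradiction. This proves the first assertion.

Let $U_Y$ have $\mu_{\min}\ge-\eps$, and let $Y'$ be a higher model on which it is a subbundle. Exterior differentiation gives a morphism of bundles $U_Y\to\bigwedge^2Q_{Y'}$. The target has $\mu_{\max}\le-2\eps$ by \eqref{tensor}, so this morphism is zero. Thus $dM\subset M\wedge\Omega$. The derivations of $\F$ that annihilate $M$ therefore form a Lie algebra $\mathcal H$, whose field of constants is $K$.

Fix $Y$ and a very ample $L$ on $Y$, and put $\rho=\rk Q_Y$. Let $\sigma\in\F^h$ be the vector of ratios of a basis of $H^0(Y,L^m)$ to its first member. Let $J_j\subset\F^h$ be spanned by the vectors $\xi_1\cdots\xi_i\sigma$ with $i\le j$ and $\xi_l\in\mathcal H$. We regard $J_j$ as a subbundle of the trivial bundle, so that $J_0=L^{-m}$. On a high model $Y'$, the second fundamental form of $J_j$ gives a bounded surjection
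\[
(J_j/J_{j-1})\otimes Q_{Y'}^*\longrightarrow J_{j+1}/J_j.
\]
Hence $\mu_{\min}(J_j/J_{j-1})\ge j\eps-m\deg L$.

Modulo $J_{j-1}$, the expression $\xi_1\cdots\xi_j\sigma$ is symmetric and $\F$-multilinear. It vanishes if $\xi_j$ kills $\C(Y)$. So $\dim J_j\le\binom{j+\rho}{\rho}$. The space $J=\bigcup J_j$ has degree at most $0$. Therefore the indices $j\le2m\deg L/\eps$ account for at least half of its dimension, and $\dim J=O(m^\rho)$.

The annihilator of $J$ is stable under $\mathcal H$, so its reduced echelon basis has entries in $K$. Thus the coordinates of $\sigma$ span a $K$-space of dimension $O(m^\rho)$. It follows that $K\cdot\C(Y)$ has transcendence degree at most $\rho$ over $K$. So the image of $\Omega_Y$ in $\Omega/\F\,dK$ has dimension at most $\rho$. Since $\F\,dK\subset M$, this gives $M\cap\Omega_Y\subset\F\,dK$.
\end{proof}

\begin{theorem}[The key result]\label{key}
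Let $V\subset\mathcal N_{Y,B}$ satisfy $\mu_{\min}(V)>0$. Then some higher model $Z$ carries a singular algebraic foliation which is tangent to $f_Z$ and whose conormal space contains $V$.
\end{theorem}

\begin{proof}
\step{$V$ is torsion}
We show that $\dim V^{(k)}$ is bounded. Suppose not, so that $\dim V^{(k)}\ge k$ for all $k$. Put $\mu=\mu_{\min}(V)$, and define $M$ using some $\eps<\mu/2n$. Below, $C$ denotes constants independent of $k$, and degrees are taken on a sufficiently high model, which may depend on $k$.

The module $M$ is finitely generated. By Lemma \ref{M}, it is generated by $dK_0$ for a finitely generated subfield $K_0\subset K$ containing $\C(z)$. So $M=\bigcup M^j$, in the notation of Proposition \ref{jet}. Let $A=M^{j_0}$ with $j_0$ large. By that proposition,
\begin{equation}\label{upper}
\deg(M^j/A)\le0\qquad(j\ge j_0).
\end{equation}
Choose an admissible $U\supset A$. For a fixed $j_1$ we have $M^{j-j_1}\subset U^{(j-j_1)}\subset M^j$. Thus $M^j$ contains an admissible subspace of bounded codimension. Also $\mu_{\min}(M^j)\ge-C$, by Lemma \ref{der}(ii). Hence every quotient of $M^j$ has degree at least $-\eps\dim M^j-C\ge-\eps nj-C$. Together with \eqref{upper}, this shows that
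\begin{equation}\label{sub}
\text{every subspace of $M^j/A$ has degree at most $\eps nj+C$.}
\end{equation}

Put $W_k=A+\Omega_Y+V^{(k)}$. A good filtration of an $\F[\nabla]$-module induces a good filtration on each submodule. So $W_k\cap M\subset M^{k+j_2}$ for a fixed $j_2$. The bundle $W_k/(W_k\cap M)$ has degree at most $0$, by Lemma \ref{M}. Thus \eqref{sub} gives
\[
\deg(W_k/A)\le\eps nk+C.
\]
On the other hand, Lemma \ref{der}(iii) gives surjections $V\to W_i/W_{i-1}$ of height at most $\mu/2$, for $1\le i\le k$. By \eqref{slope},
\[
\deg(W_k/A)\ge\tfrac\mu2\dim(W_k/W_0)-C\ge\tfrac\mu2k-C.
\]
These bounds are incompatible for large $k$.

\step{The torsion is integrable}
This is a known fact in control theory (cf.\ \cite{Po}); we include the proof. We have $\Omega=\F\,dz\oplus\ker\iota$ as $\F[\nabla]$-modules. Let $\mathcal T$ be the torsion submodule of $\ker\iota$. It is finite-dimensional and contains $V$. Put $\mathcal T'=\mathcal T\oplus\F\,dz$. Then $\Omega/\mathcal T'$ is a free $\F[\nabla]$-module.

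Exterior differentiation induces a map of $\F[\nabla]$-modules $\mathcal T'\to\bigwedge^2_\F(\Omega/\mathcal T')$. The target is torsion-free. Indeed, for the filtration by total order, $\nabla$ acts on the associated graded space as multiplication by $t_1+t_2$ on vector-valued polynomials in $t_1,t_2$. So the map is zero.

Thus for $\omega\in\mathcal T$ we have $d\omega\equiv dz\wedge\beta$ modulo $\mathcal T\wedge\Omega$, with $\iota\beta=0$. Contracting gives $\beta\equiv\nabla\omega\equiv0$ modulo $\mathcal T$. Hence $d\mathcal T\subset\mathcal T\wedge\Omega$. On any model $Z$ on which $\mathcal T$ is spanned by rational forms, it defines a foliation. This foliation is tangent to $f_Z$ because $\iota\mathcal T=0$.
\end{proof}

\section{Variation of the Divisor}\label{var}

Fix a standard chart $\C^n\subset\PP^n$, and put $\hat p=(1,p)$ for $p\in\C^n$. We identify forms with their dehomogenizations. Let $F=(F_1,\dots,F_q)$, with $\deg F_j\le d_j$, range over the unit ball of the space of such tuples. Let $G=(G_1,\dots,G_q)$ range over the monomial basis of this space.

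We use three standard facts.
\begin{enumerate}
\item[(a)] In a fixed number of variables, quantifier elimination and semialgebraic selection increase the number and the degrees of the defining polynomials at most polynomially \cite{BPR}.
\item[(b)] If a holomorphic function $h$ on the unit disc has no zeros and takes each value at most $\nu$ times, then $|h'(0)|\le4\nu|h(0)|$ \cite[Chapter 5]{Ha}.
\item[(c)] (Fefferman--Shvartsman \cite{FS}.) Assign a compact convex subset of $\mathbb R^{2n}$ to each point of a metric space. If the restriction to every set of at most $2^{2n}$ points has a $\Lambda$-Lipschitz selection, then there is a global $\gamma(n)\Lambda$-Lipschitz selection.
\end{enumerate}

\begin{lemma}\label{sard}
For all $l,a\ge1$ there is $C=C(l,a,n,d)$ with the following property. Let $m\ge2$ and $\Lambda=m^C$. Let $R_1,\dots,R_n$ be polynomials of degree at most $m^a$ in $b\in\mathbb R^l$ and $p\in\C^n$, holomorphic in $p$. Then, for $F$ outside a set of measure $m^{-a}$, for \emph{every} $b$ and every $G$ there are $\zeta\in\C^l$ and a $\Lambda$-Lipschitz map $v:\C^n\to\C^n$ such that, on $\C^n$,
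\begin{gather}
|v|\le\Lambda|\hat p|,\qquad|G_j+dF_j(v)|\le\Lambda|F_j|\quad(1\le j\le q),\label{v1}\\
|\zeta\cdot\partial_bR_i+d_pR_i(v)|\le\Lambda|R_i|\quad(1\le i\le n).\label{v2}
\end{gather}
\end{lemma}

\begin{proof}
First let $h(F)$ be a real semialgebraic function of complexity $m^{O(1)}$. On a coordinate line it is piecewise a branch of an algebraic function of degree $m^{O(1)}$, with $m^{O(1)}$ break points, zeros and singular points. By (b) and Fubini's theorem,
\begin{equation}\label{logder}
|\operatorname{grad}h|\le\Lambda|h|\quad\text{outside a set of measure $m^{O(1)}/\Lambda$}.
\end{equation}

Fix $G$. Call $F$ \emph{bad} if there is $b$ with the following property. For every $\zeta$ there are points $p_1,\dots,p_L$, $L=2^{2n}$, at which \eqref{v1} and \eqref{v2} have no solutions $v_1,\dots,v_L$ with $|v_\alpha-v_\beta|\le\Lambda|p_\alpha-p_\beta|$. By (a), the bad set is semialgebraic of complexity $m^{O(1)}$, uniformly in $\Lambda$.

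On the bad set choose such a $b=b(F)$ semialgebraically. It is differentiable almost everywhere. Put $\zeta=\partial_Gb$, the $(1,0)$-derivative in the direction $G$. For this $\zeta$ choose the points $p_\alpha(F)$ semialgebraically, and put $v_\alpha=\partial_Gp_\alpha$. Then
\[
\partial_G\bigl(F_j(p_\alpha)\bigr)=G_j(p_\alpha)+dF_j(v_\alpha),\qquad
\partial_G\bigl(R_i(b,p_\alpha)\bigr)=\zeta\cdot\partial_bR_i+d_pR_i(v_\alpha).
\]
Apply \eqref{logder}, with a fixed fraction of $\Lambda$, to the real and imaginary parts of $F_j(p_\alpha)$, of $R_i(b,p_\alpha)$, and of the coordinates of $p_\alpha$ and $p_\alpha-p_\beta$. Outside a set of measure $m^{O(1)}/\Lambda$, the $v_\alpha$ are solutions, contrary to the choice of the $p_\alpha$. So the bad set itself has measure at most $m^{O(1)}/\Lambda$.

At each point $p$, conditions \eqref{v1} and \eqref{v2} define a compact convex set. If $F$ is not bad, (c) therefore gives $v$, after enlarging $C$.
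\end{proof}

We now define the null set of the Main Theorem. Put $c=1/(4n)$. Fix $e\ge n$ and $1\le s<n$, and split the coordinates as $p=(x,y)\in\C^s\times\C^{n-s}$. Regard $p$ as the first $n$ coordinates of $\C^e$. A \emph{datum} is a point $b_0\in\C^e$ together with polynomial vector fields $\xi_1,\dots,\xi_s$ on $\C^e$ of degree at most $e$. For $i\le n-s$, consider the linear conditions
\begin{equation}\label{osc}
(\xi^\alpha R)(b_0)=0\qquad(|\alpha|<m^{1+3c})
\end{equation}
on a polynomial $R(x,y_i)$ of degree at most $m$. For large $m$ they have a nonzero solution, since $s(1+3c)<s+1$.

Let $\Theta$ be the matrix of \eqref{osc}. Its entries are polynomials of degree $m^{O(1)}$ in the datum. As $t\downarrow0$, the matrix $t(t+\Theta^*\Theta)^{-1}$ tends to the projection onto $\ker\Theta$. So some nonzero solution is a limit of multiples of a fixed column of the adjugate matrix of $t+\Theta^*\Theta$. Take as parameters the datum, $t$, the multiples, and an additive constant for each $i$. We obtain $m^{O(1)}$ families $(R_i)$ as in Lemma \ref{sard}, with $l$ independent of $m$.

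By the Borel--Cantelli lemma, almost every $F$ has the following property. For every standard chart, every $e$, every splitting of the coordinates and all large $m$, the conclusion of Lemma \ref{sard} holds for all these families, with an exponent $C$ independent of $m$. We call such an $F$ \emph{generic}.

Now consider a foliation on a model, tangent to the tautological curve. Suppose that the model maps to $\PP^n$, and that the images of general leaves have dimension $s<n$. We pass to an affine open subset $Z$, closed in some $\C^e$, whose first $n$ coordinates give the map to $\C^n$.

After permuting coordinates and shrinking $Z$, we can complete $x_1,\dots,x_s$ to coordinates along the leaves, with dual commuting regular vector fields $\xi_1,\xi_2,\dots$. The $\xi_j$ with $j>s$ kill $p$. So each plaque projects onto a graph $y=\phi(x)$, whose conormal space is spanned by
\[
\omega_i=dy_i-\sum_{j\le s}(\xi_jy_i)\,dx_j\qquad(i\le n-s).
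\]
Enlarging $e$, we may assume that $\xi_1,\dots,\xi_s$ extend to fields of degree at most $e$ on $\C^e$.

View $f_Z$ as a meromorphic map to $\C^e$. Let $g$ be the Blaschke product of the disc $|z|<r+3/(2T)$ whose zeros are the poles of $f_Z$. Fix $\eta>0$ and let $m\ge e^{\eta T}$. Below, $o(1)$ refers to $r\to\infty$, uniformly in $m$. We have $rT=m^{o(1)}$. By \eqref{ldl} and the Poisson--Jensen formula,
\begin{equation}\label{moderate}
|g|\le1,\qquad|gf_Z|\le\exp(m^{o(1)})\qquad(|z|\le r+1/T).
\end{equation}
Put
\[
\Delta=\{|z|<r+1/(2T)\},\qquad\delta=\exp(-m^c),\qquad\lambda=\exp(-m^{c/2}).
\]

\begin{proposition}\label{hol}
Let $F$ be generic. There are $k$ and $C$, independent of $\eta$, with the following property for all large $r$ and all $m\ge e^{\eta T}$. For each $G$ there is $v_G$ satisfying \eqref{v1} with $\Lambda=m^C$, such that each function $g^k\omega_i(v_G\circ f)$ differs from a holomorphic function on $\Delta$ by at most $\lambda^{1/2}$.
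\end{proposition}

\begin{proof}
Fix a point $z_0$ which is not a pole of $f_Z$, and use the datum with $b_0=f_Z(z_0)$. For each $i$, our families approximate a solution $R_i^0$ of \eqref{osc} whose maximum on the unit polydisc is $1$. Choose members $R_i$ as close to $R_i^0$ as we wish. By varying the additive constants, we make them reduced. Let $v=v_G$ be given by Lemma \ref{sard}. Fix $i$, drop it from $R_i^0$ and $R_i$, and put $\dot R=\zeta\cdot\partial_bR$. This is a polynomial in $(x,y_i)$, and by \eqref{v2}
\begin{equation}\label{tangent}
\dot R+dR(v)=0\quad\text{on }\{R=0\}.
\end{equation}

\step{The hypersurface follows the plaques}
Let $z\in\Delta$ with $|g(z)|\ge\lambda$. Then $|f_Z(z)|\le\delta^{-o(1)}$. Integrating the fields $\xi_j$, we see that the graph $y=\phi(x)$ attached to $f_Z(z)$ is defined on a ball of radius $\delta^{o(1)}$ about $x(z)$, and is bounded there by $\delta^{-o(1)}$. The Taylor coefficients of $R^0(x,\phi_i(x))$ at $x(z)$ are $(\xi^\alpha R^0)(f_Z(z))/\alpha!$.

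Let $|\alpha|\le30m$. Then $\xi^\alpha R^0$ has degree $O(m)$. By \eqref{moderate}, $g^{O(m)}(\xi^\alpha R^0)(f_Z)$ is holomorphic and at most $\exp(m^{1+o(1)})$ on $|z|\le r+1/T$. Near $z_0$ the curve lies in the plaque of $b_0$. So by \eqref{osc} this function vanishes at $z_0$ to order at least $m^{1+3c}-30m$. By Schwarz's lemma it is at most $\exp(-m^{1+3c-o(1)})$ on $\Delta$. Hence these Taylor coefficients are at most $\exp(-m^{1+2c})$. The remainder is bounded by Cauchy's estimates, and we obtain
\[
|R(x,\phi_i(x))|\le\delta^{20m}\qquad\text{on the ball }\mathbb B=\{|x-x(z)|\le3\delta\}.
\]
If $R$ has no zero within distance $\epsilon$ of a point $P$, then $|R(P')|\le|R(P)|(1+|P-P'|/\epsilon)^m$ for all $P'$. Take $P'$ in the unit polydisc. We conclude that
\begin{equation}\label{near}
\operatorname{dist}\bigl((x,\phi_i(x)),\{R=0\}\bigr)\le\delta^{11}\qquad(x\in\mathbb B).
\end{equation}

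\step{The normal velocity is almost holomorphic}
Put $\psi(x)=(dy_i-d\phi_i)\bigl(v(x,\phi(x))\bigr)$. Its Lipschitz constant on $\mathbb B$ is at most $\delta^{-o(1)}$. Let $\Phi$ be the Taylor polynomial of $\phi_i$ of degree $10$ at $x(z)$. Change it by an arbitrarily small constant so that $R(x,\Phi(x))\not\equiv0$. Let $\Sigma\subset\C^s$ be the union of the zero sets of $R(x,\Phi(x))$ and of the leading coefficient and the discriminant of $R$ in $y_i$. It has degree at most $m^3$. Put $\tau=\delta^2$. The points within distance $m^3\tau$ of $\Sigma$ form a proportion at most $\delta^{2-o(1)}$ of $\mathbb B$.

Let $x_1$ be any other point with $|x_1-x(z)|\le\delta$. By \eqref{near}, some sheet $y_i=\sigma(x)$ of $\{R=0\}$ passes within $\delta^{11}$ of $(x_1,\phi_i(x_1))$. This sheet is holomorphic on the ball of radius $m^3\tau$ about $x_1$. There $\sigma-\Phi$ has no zeros, and on each complex line it is constant or at most $10m$-valent. By (b), $|\sigma-\Phi|=O(\delta^{10})$ on the ball of radius $2\tau$. So $|d\sigma-d\phi_i|=O(\delta^8)$ on the ball of radius $\tau$.

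By \eqref{tangent}, the value of $(dy_i-d\sigma)(v)$ on the sheet equals $-\dot R/R_{y_i}$, which is holomorphic in $x$. As $v$ is Lipschitz, $\psi$ differs from this function by at most $\delta^7$ on the last ball. Let $\chi_\tau,\chi_\delta$ be standard mollifiers on $\C^s$. We get $|\bar\partial(\psi*\chi_\tau)(x_1)|\le\delta^4$. At the remaining points we have the bound $\delta^{-o(1)}$. Therefore
\[
|\bar\partial(\psi*\chi_\tau*\chi_\delta)(x(z))|\le\delta^{2-o(1)}.
\]
Put $A(z)=(\psi*\chi_\tau*\chi_\delta)(x(z))$. Nearby values of $z$ give the same graph $\phi$, since the curve is tangent to the foliation. So on $\Delta\cap\{|g|>\lambda\}$,
\[
|\bar\partial A|\le\delta^{1/2},\qquad|A-\omega_i(v\circ f)|\le\delta^{1/2}.
\]

\step{The end of the proof}
By \eqref{v1} and \eqref{moderate}, we can fix $k$ so that $|g^k\omega_i(v\circ f)|\le|g|^2\exp(m^{o(1)})$. Let $\vartheta$ be a fixed cut-off function of $|g|/\lambda$, equal to $0$ for $|g|\le\lambda$ and to $1$ for $|g|\ge2\lambda$. Then $\vartheta g^kA$ differs from $g^k\omega_i(v\circ f)$ by at most $\lambda^{1-o(1)}$ on $\Delta$, and $|\bar\partial(\vartheta g^kA)|\le\lambda^{1-o(1)}$. Subtracting the Cauchy transform of $\bar\partial(\vartheta g^kA)$ gives the required holomorphic function.
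\end{proof}

\section{Proof of the Main Theorem}

Let $F$ be generic, and such that $D=\{F_1\cdots F_q=0\}$ has simple normal crossings. In case (i) put $(X,B)=(\PP^n,D)$. In case (ii) put $(X,B)=(D,0)$. Let $f:\C\to X$ be transcendental and not contained in $B$, and fix a sequence of radii satisfying \eqref{borel}. Put
\[
\mathcal N=\ker\bigl(\iota:f^*\Omega_X(\log B)\to\F\bigr).
\]
This is a bundle of rank $\dim X-1$ on a model of $\C(z,f)$.

\begin{proposition}\label{bound}
Every nonzero subspace $V\subset\mathcal N$ with $\mu_{\min}(V)>0$ satisfies $\deg V\le\rk V$.
\end{proposition}

\begin{proof}
Choose a model $Y\to X$ on which the reduced inverse image $B_Y$ of $B$ has simple normal crossings. The map $V\to\mathcal N_{Y,B_Y}$ is bounded. Its image is zero or has $\mu_{\min}>0$. By Theorem \ref{key}, there is a foliation tangent to the curve such that $V$ annihilates the images of its leaves.

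Choose a standard chart which meets $f(\C)$, and take $Z$ and the $\omega_i$ as in Section \ref{var}. Put $\rho=\rk V$. A generator $\beta$ of $\det V$ is represented by a combination of wedge products of the $\omega_i$, with coefficients in $\F$. After passing to a higher model and shrinking, we may assume that these coefficients are regular on $Z$, that $Z$ maps to $X\setminus B$, and that $\beta$ has no zeros on $Z$. Write $\|\beta\|$ for its norm in $\bigwedge^\rho\Omega_X(\log B)$.

\step{Logarithmic vector fields}
Let $v_G$ be as in Proposition \ref{hol}, and extend it linearly in $G$. Regard a form of degree $d_j$ as a tuple supported in the $j$-th place. Write $X_0,\dots,X_n$ for the homogeneous coordinates, and $\hat p=(p_0,\dots,p_n)$. Let $\mathcal U$ be the finite family of vector fields
\[
p_a(\xi+v_{\xi F}),\qquad p_av_{F_j},\qquad p_bv_{X_aP}-p_av_{X_bP}.
\]
Here $0\le a,b\le n$, the field $\xi$ runs through a basis of $\mathfrak{gl}_{n+1}$, and $P$ runs through the monomials of degree $d_j-1$ in the $j$-th place. By \eqref{v1}, on $X\cap\C^n$ they take values in $T_X(-\log B)$ and have norm $O(\Lambda|\hat p|)$.

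They also span, with constants independent of $m$. Indeed, a unit vector of $T_X(-\log B)$ at $p\notin B$ is the value of a bounded $\xi$ with $(\xi F_j)(\hat p)=c_jF_j(\hat p)$, where the $c_j$ are bounded. If $|p_b|$ is maximal, we can write
\[
\xi F_j-c_jF_j=\sum_a\bigl(X_a-(p_a/p_b)X_b\bigr)P_{ja}
\]
with bounded $P_{ja}$. So the value of $p_b\xi=p_b(\xi+v_{\xi F})-p_bv_{\xi F}$ at $p$ is a bounded combination of members of $\mathcal U$. Hence, along the curve,
\begin{equation}\label{span}
C^{-1}\|\beta\|\,|\hat p|^\rho\le\max_{\mathbf u\in\mathcal U^\rho}|\beta(\mathbf u)|\le C\Lambda^\rho\|\beta\|\,|\hat p|^\rho.
\end{equation}

\step{A subharmonic function}
By Proposition \ref{hol} and \eqref{moderate}, for a fixed large $k$ each $g^k\beta(\mathbf u)$ is within $\lambda^{1/3}$ of a holomorphic function $h_{\mathbf u}$ on $\Delta$. Put
\[
w=|g|^k\|\beta\|\,|\hat p|^\rho,\qquad t=\log(1/|g|),\qquad\gamma=c/4,\qquad\Delta_m=\Delta\cap\{t<m^\gamma\}.
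\]
By the Nullstellensatz, $\|\beta\|$ is bounded below by a negative power of $2+|f_Z|$. So $w\ge\exp(-O(m^\gamma))$ on $\Delta_m$, which is much larger than $\lambda^{1/3}$. By \eqref{span}, the continuous function $\varphi_m=\log(\max_{\mathbf u}|h_{\mathbf u}|/w)$ satisfies on $\Delta_m$
\[
|\varphi_m|\le C_1\log m,\qquad dd^c\varphi_m\ge\Xi:=c_1(\det V)-\rho f^*\omega_{FS}.
\]
Here $dd^c\log|z|$ is the Dirac mass, the form $\Xi$ is smooth on $\C$, and $C_1\ge1$ is independent of $\eta$, $r$ and $m$.

The complement of $\Delta_m$ may carry much of the area of $f$, so we glue different values of $m$. On $\Delta_m$ put
\[
\Phi_m=\varphi_m-m^{-\gamma/2}t-2C_1\log m.
\]
Then $dd^c\Phi_m\ge\Xi$ and $\Phi_m\le-\log m$. Where $m^\gamma/2\le t<m^\gamma$, we have
\[
\Phi_m\le-\tfrac12m^{\gamma/2}<-1-6C_1\log m\le\Phi_{m^2}.
\]
Let $m_0=\lceil e^{\eta T}\rceil$. Let $\Phi(z)$ be the maximum of $\Phi_m(z)$ over those $m=m_0,m_0^2,m_0^4,\dots$ for which $z\in\Delta_m$. Away from the zeros of $g$, this is locally a finite maximum, and no term is active near the edge of its domain. So $dd^c\Phi\ge\Xi$ there. As $\Phi\le0$, this inequality extends across the zeros of $g$.

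Fix a circle $|z|=r_0$ containing no pole of $f_Z$. On it $t=O(T)$, so $\Phi\ge\Phi_{m_0}\ge-1-3C_1\log m_0$. Jensen's formula between the radii $r_0$ and $r$ gives
\[
T(r,\det V)-\rho T\le3C_1\log m_0+O(1).
\]
Hence $\deg V\le\rho+3C_1\eta$. Since $\eta>0$ is arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first show that, for transcendental $f$,
\begin{equation}\label{N}
\deg\mathcal N\le\rk\mathcal N=\dim X-1.
\end{equation}
Otherwise choose $\mu>0$ with $\deg\mathcal N-\mu\rk\mathcal N>\rk\mathcal N$. Let $V\subset\mathcal N$ have least dimension among the subspaces with
\[
\deg V-\mu\rk V\ge\deg\mathcal N-\mu\rk\mathcal N.
\]
Then $V\ne0$, every nonzero quotient of $V$ has slope greater than $\mu$, and $\deg V>\rk V$. This contradicts Proposition \ref{bound}.

In both cases $K_X+B=\mathcal O(d-n-1)$. By Lemma \ref{der}(i) and \eqref{slope}, the line bundle $f^*\Omega_X(\log B)/\mathcal N$ has degree at most $[N_f^{[1]}(r,B)]$. So \eqref{N} gives
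\begin{equation}\label{final}
d-n-1-[N_f^{[1]}(r,B)]\le\dim X-1.
\end{equation}

In case (i), suppose that \eqref{smt} fails on a set of radii of infinite measure. We can choose our sequence inside that set, subject to \eqref{borel}. Then $[N_f^{[1]}(r,D)]\le d-2n-\eps$, contradicting \eqref{final}. In case (ii), \eqref{final} reads $d\le2n-1$. This proves the theorem for transcendental curves.

Finally, let $f$ be rational and nonconstant, and apply the above to $f\circ\exp$. In case (ii) we get a contradiction. In case (i) we get $(d-2n)\deg f\le\#\bigl(f^{-1}(D)\cap\C^*\bigr)$, which implies \eqref{smt}.
\end{proof}

\end{document}
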